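\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\N{\mathbb N}\def\T{\mathbb T}
\def\M{\mathbb M}\def\F{\mathbb F}\def\P{\mathbb P}\def\E{\mathbb E}
\def\eps{\epsilon}

\title{A Critical Constant for Homological Percolation:\\ Area and Perimeter Laws in Random \v Cech Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when the random \v Cech complex on the flat $d$-torus acquires the $k$-cycles of the torus. For every $1\le k\le d-1$ and every coefficient field, this happens at a critical density that does not depend on the number $n$ of points, as conjectured by Bobrowski and Skraba. Below it, a giant $k$-cycle has probability $\exp(-\Theta(n^{k/d}))$. Above it, all of them are present except with probability $\exp(-\Theta(n^{(d-k)/d}))$. At the same density, the probability that the boundary of a large $k$-cube is null-homologous in the Poisson Boolean model passes from an area law to a perimeter law. Thus there is no intermediate phase, in any dimension or codimension. The main tool is a resampling theorem: up to an arbitrarily small sprinkling, the space of cycles that can be filled inside a large box does not depend on the points in its middle.
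\end{abstract}

\tableofcontents

\section{Introduction}

A basic fact about random geometric graphs is that their phase transition is sharp. Place balls of radius $r$ around a Poisson process of intensity $n$, and let $\Lambda=\omega_dnr^d$ be the mean number of points in a ball. There is a constant $\Lambda_c$ with two properties \cite{MR,Pen,BS}.
\begin{enumerate}
\item In $\R^d$, the probability that the balls connect two distant points decays exponentially if $\Lambda<\Lambda_c$, and is bounded away from zero if $\Lambda>\Lambda_c$.
\item On the torus $\T^d=\R^d/\Z^d$, with high probability, the balls contain no non-contractible loop if $\Lambda<\Lambda_c$, and contain loops in all directions if $\Lambda>\Lambda_c$.
\end{enumerate}

Both statements have versions in which paths are replaced by $k$-dimensional surfaces. For the first, one asks whether the boundary of a $k$-cube of side $L$ is null-homologous in the random set. The probability obeys an \emph{area law} if it is $\exp(-\Theta(L^k))$, and a \emph{perimeter law} if it is $\exp(-\Theta(L^{k-1}))$. Aizenman, Chayes, Chayes, Fr\"ohlich and Russo \cite{ACCFR} showed, in combination with \cite{GM}, that random plaquettes in $\Z^3$ pass directly from one law to the other. They also raised the possibility of an intermediate phase in higher dimensions. Duncan and Schweinhart \cite{DS} extended the theorem to $k=d-1$ in $\Z^d$. In these cases the objects dual to the surfaces are paths.

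For the second statement, let $\mathcal C_r$ be the \v Cech complex of the balls on $\T^d$, and consider the natural map
\[ j_*:H_k(\mathcal C_r)\to H_k(\T^d). \]
Bobrowski \cite{Bob} located the point from which $j_*$ is an isomorphism. For $1\le k\le d-2$ it is $\Lambda=\log n+(k-1)\log\log n$. One step of his proof shows that $j_*$ is onto when $\Lambda\ge\log n$ \cite[Section 5.4]{Bob}. Bobrowski and Skraba \cite{BS} then found that the \emph{giant} cycles, those with a nonzero image, appear while $\Lambda$ is still bounded. They obtained constants $0<\Lambda_{0,k}\le\Lambda_{1,k}<\infty$ such that, with failure probability at most $\exp(-cn^{1/d})$,
\begin{equation}\label{eq:BS}
j_*=0\ \text{ if }\Lambda<\Lambda_{0,k},\qquad j_*\text{ is onto if }\Lambda>\Lambda_{1,k}.
\end{equation}
They proved that the two constants agree for $k=1$, and conjectured this for all $k\le d-1$. Duncan, Kahle and Schweinhart \cite{DKS} proved that two lattice models have a narrow threshold whose location may depend on the size of the torus. They showed that the location converges for $k=1$, $k=d-1$ and, by self-duality, $k=d/2$.

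In this paper we prove both statements for the union of balls, in every degree $1\le k\le d-1$ and with a common critical constant. When $2\le k\le d-2$, neither the surfaces nor their duals are paths. There are no clusters to explore, and two surfaces can be glued only if they match along their entire common boundary. We therefore work with the vector space of \emph{all} cycles on the boundary of a box that can be filled inside it. We prove that this space survives when the middle of the box is resampled, provided that $\Lambda$ is slightly increased. A giant cycle on one torus can then be lifted to a periodic surface, and transferred box by box to an independent process on a much larger space.

\paragraph{Other related work.} Sharp transitions are known for giant cycles in self-dual Voronoi percolation \cite{SS} and for infinite tubes of plaquettes \cite{KBS}. Giant $1$-cycles on general manifolds are treated in \cite{Gor}. Our proof borrows several ideas. The bound on pivotal probabilities is a linear-algebra form of the two-arm estimate \cite{AKN}. That estimate was combined with Talagrand's hypercontractive inequality \cite{Tal} in \cite{DKT}. Interpolation between two correlated copies is a standard route to superconcentration \cite{Cha}. Lemma \ref{lem:boost} adapts Bourgain's booster argument \cite{Fri}, see also \cite{KLLM}. Finally, we use the Lipschitz surfaces of \cite{DDGHS}.

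\paragraph{Organization.} Section 2 introduces the objects we use, and Section 3 states the results. The proofs occupy Sections 4--7, and each of Sections 4--6 relies on one statement proved in the next. Section 8 lists open problems. The appendix contains the Fourier-analytic estimates.

\section{Preliminaries}

Fix $d\ge2$, $1\le k\le d-1$ and a field $\F$. All chains have coefficients in $\F$. By the Nerve Lemma we identify the homology of $\mathcal C_r$ with that of the union of balls.

\subsection{The occupied and vacant sets}

We work on $\R^d$, on $\T_L^d=\R^d/L\Z^d$, and on products of circles and lines. A \emph{Poisson process} $\Pi$ on such a space will mean a unit-rate process of pairs $(z,t)$, where $z$ is a location and $t>0$ is a mark. For $s>0$, let $O_s$ be the union of the closed balls of radius $s$ around the points with mark at most $s$. After scaling, $O_s\subset\T_L^d$ is the model of the introduction, with
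\[ \Lambda=\omega_ds^{d+1},\qquad n=sL^d. \]
For $s<0$, let $O_s$ be the complement of $O_{|s|}$. We call $s$ the \emph{level}. For either sign, $O_s$ increases with $s$, so occupied and vacant sets can be treated together. Levels that are compared always have the same sign, and their absolute values lie in a fixed compact interval $\mathcal I\subset(0,\infty)$.

\subsection{Discretization and deformations}

Fix a small mesh $\eps$ with $1/\eps\in\N$. A \emph{site} is a closed cube of the $\eps$-grid, and distances between sites are measured between centers. Let $|t_e|$ be the least mark in the site $e$, and give $t_e$ the sign of the levels under consideration. The $|t_e|$ are independent exponential variables of rate $\eps^d$. The set of sites \emph{open} at level $s$ is $x_s=\{e:t_e\le s\}$.

Let $x$ be a set of sites. For $s>0$, let $X(x,s)$ be the union of the sites within distance $s$ of $x$. For $s<0$, let it be the union of the sites at distance more than $|s|$ from the complement of $x$. This set increases with $x$ and $s$. We write $X_s(\Pi)=X(x_s,s)$.

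A \emph{deformation} is a map $\phi(z)=z+\psi(z)$, where $\psi$ is $\eps$-Lipschitz. It is a homeomorphism. Let $\Pi^\phi$ be the image of $\Pi$ under
\[ (z,t)\mapsto(\phi(z),\,t/\det D\phi(z)). \]
This map preserves Lebesgue measure, so $\Pi^\phi$ is again a Poisson process.

\begin{lem}\label{lem:deform}
There is $C_0=C_0(d,\mathcal I)$ such that, with $\ell:=C_0\eps$,
\[ O_{s-\ell}\subset X_s\subset O_{s+\ell},\qquad X_{s-\ell}(\Pi^\phi)\subset\phi(X_s(\Pi))\subset X_{s+\ell}(\Pi^\phi). \]
\end{lem}
\begin{proof}
Rounding to the grid changes distances by $O(\eps)$. A deformation changes distances and marks by a factor $1+O(\eps)$.
\end{proof}

\subsection{Filling spaces}

All boxes are unions of sites. We write $C_k$ for cubical chains. A singular chain in a cubical set, with cubical boundary, can be replaced by a homologous cubical chain in the cells that meet it. We do this without comment. For a box $U$ and a cubical set $X$, define the \emph{filling space}
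\[ Z_U(X)=\partial C_k(X\cap U)\,\cap\, C_{k-1}(\partial U). \]

\begin{lem}\label{lem:surgery}
Suppose that $X\setminus\operatorname{int}U\subset X'$ and $Z_U(X)\subset Z_U(X')$. Let $c$ be a $k$-chain in $X$ whose boundary lies outside $\operatorname{int}U$. Then there is a cycle $z$ in $U$ such that $c+z$ lies in $X'$.
\end{lem}
\begin{proof}
Let $c_1$ be the part of $c$ in $U$. Then $\partial c_1\in Z_U(X)$, so $\partial c_1=\partial c_1'$ for a chain $c_1'$ in $X'\cap U$. Take $z=c_1'-c_1$.
\end{proof}

The same surgery can be performed in disjoint boxes simultaneously.

\subsection{Notation}

For subspaces $A,B$ of a finite-dimensional vector space, put $[A:B]=\dim((A+B)/B)$. This quantity vanishes exactly when $A\subset B$, and
\[ [A:B']\le[A:B]+[B:B'],\qquad [A:B\cap B']\le[A:B]+[A:B'],\qquad [A:B]=[B^\perp:A^\perp]. \]
We write $B(e,\rho)$ for the box of radius $\rho$ around $e$. The positive constants $C,c$ may depend on $\eps$ and on other fixed parameters, but not on the sizes of boxes or tori. The constants $C_0,c_0$ depend only on $d$ and $\mathcal I$.

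\section{Outline of the results}

Our first result shows that the two constants in \eqref{eq:BS} can be taken equal, and gives the correct exponents.

\begin{thm}\label{thm:torus}
There is $\Lambda_k=\Lambda_k(d,\F)\in(0,\infty)$ such that, for fixed $\Lambda$ and $n\to\infty$,
\begin{align*}
\P(j_*\ne0)&=\exp(-\Theta(n^{k/d}))&&\text{if }\Lambda<\Lambda_k,\\
\P(j_*\text{ is not onto})&=\exp(-\Theta(n^{(d-k)/d}))&&\text{if }\Lambda>\Lambda_k.
\end{align*}
\end{thm}

In terms of hitting times, let $T$ be the birth radius of any of the $\binom dk$ giant $k$-cycles in the \v Cech filtration. Then $\omega_dnT^d\to\Lambda_k$ in probability.

Next, consider the union of unit balls around a Poisson process of intensity $\Lambda/\omega_d$ in $\R^d$. Let $\gamma_L$ be the boundary of $[-L,L]^k\times\{0\}^{d-k}$. Let $\mathcal W_L$ be the event that $\gamma_L$ is contained in the union and is null-homologous in it.

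\begin{thm}\label{thm:wilson}
With the same constant $\Lambda_k$, as $L\to\infty$,
\[ \P(\mathcal W_L)=\begin{cases}\exp(-\Theta(L^k))&\Lambda<\Lambda_k,\\ \exp(-\Theta(L^{k-1}))&\Lambda>\Lambda_k.\end{cases} \]
\end{thm}

Both theorems rest on the following statement. It holds at every level, for the occupied and for the vacant set.

\begin{thm}\label{thm:resample}
Let $g>0$, and let $\eps$ be small enough in terms of $d,\mathcal I,g$. Let $Q$ be a cube of side $N$, and $2Q$ the concentric cube of side $2N$. Obtain $\Pi'$ from $\Pi$ by resampling the points in $Q$. Then for every level $s$,
\[ \lim_{N\to\infty}\P\big(Z_{2Q}(X_s(\Pi))\subset Z_{2Q}(X_{s+g}(\Pi'))\big)=1. \]
\end{thm}

The filling space can have dimension of order $N^{d-1}$, while hypercontractivity gains only a small power of $N$. We prove an inequality that gains this power in every quotient of the space (Proposition \ref{prop:contract}), and iterate it. The obstacle to such an inequality is a rare local pattern that creates a new filling. Deformations move these patterns to a small set of prescribed locations. As a result, all the fillings they create lie in one space of low dimension (Lemma \ref{lem:screen}).

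\section{The phase transitions}

Let $\M$ be $\R^k$ or $\T^k_L$, and write the points of $\M\times\R\times\R^{d-k-1}$ as $(u,y,v)$. A \emph{sheet} is a locally finite $k$-cycle whose projection to $\M$ is proper and has nonzero degree in $\F$. We say that $(s,k)$ \emph{percolates} if
\[ \limsup_{w\to\infty,\ w\in8\N}\P(O_s\subset\T^d_w\text{ contains a giant $k$-cycle})>0. \]

\begin{prop}\label{prop:sheet}
Suppose that $(s,k)$ percolates, and let $s'>s$ have the same sign. There are $W,C,c>0$ such that the following holds for $\M=\R^k$, and for $\M=\T^k_L$ with $L\in W\N$. There is a random $1$-Lipschitz function $h:\M\to[0,\infty)$ with $\P(h(u)>t)\le Ce^{-ct}$, such that almost surely $O_{s'}$ contains a sheet inside
\[ \{|y-h(u)|\le W,\ |v|\le W\}. \]
The function $h$ depends only on the points with $|v|\le W$ and, when $s>0$, only on those with mark at most $s'$.
\end{prop}

We prove this in Section 5.

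\begin{proof}[Proof of Theorem \ref{thm:torus}]
Let $s_k=\inf\{s>0:(s,k)\text{ percolates}\}$ and $\Lambda_k=\omega_ds_k^{d+1}$. By \eqref{eq:BS}, $0<s_k<\infty$. Poincar\'e--Lefschetz duality gives the exact sequence
\[ H_{d-k}(O_{-s})\to H_{d-k}(\T^d_L)\cong H^k(\T^d_L)\to H^k(O_s). \]
Hence $O_s$ has no giant $k$-cycle if and only if $O_{-s}$ carries all of $H_{d-k}(\T_L^d)$. In particular, $(-s,d-k)$ percolates whenever $0<s<s_k$.

Let $s'>s_k$, and let $L\in W\N$ be large. In Proposition \ref{prop:sheet} we have $\max h\le L/2$ except with probability $e^{-cL}$. Therefore, in $\T^d_L$, the region $\{-W\le y\le L/2+W,\ |v|\le W\}$ contains a sheet of $O_{s'}$ except with probability $e^{-cL}$. There are $cL^{d-k-1}$ translates of this region for which these events are independent. A sheet represents a nonzero multiple of the class of a coordinate subtorus. Permuting the coordinates, we find that $j_*$ is onto except with probability $\exp(-cL^{d-k})$. General $L$ follows by rescaling by a factor $1+O(1/L)$ and starting from a slightly lower level.

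For $0<s'<s_k$, the same argument applies to $O_{-s'}$ in degree $d-k$. It gives $\P(j_*\ne0)\le\exp(-cL^k)$.

For the lower bounds, a coordinate $k$-torus is covered with probability at least $\exp(-CL^k)$. A coordinate $(d-k)$-torus is vacant with probability at least $\exp(-CL^{d-k})$. Since $n=s'L^d$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wilson}]
After scaling, the union of balls is $O_s$ with $\omega_ds^{d+1}=\Lambda$. Covering the cube $D=[-L,L]^k$ is sufficient for $\mathcal W_L$, and covering $\gamma_L$ is necessary. Hence
\[ \exp(-CL^k)\le\P(\mathcal W_L)\le\exp(-cL^{k-1}). \]

Let $s<s_k$. Apply Proposition \ref{prop:sheet} to $O_{-s}$ in degree $d-k$, with $D$ lying in the fiber $u=0$. Do this in $cL^{k-1}$ disjoint translates of the slab $\{|v|\le W\}$ through the middle half of $D$. The functions $h$ are independent. Except with probability $\exp(-cL^k)$, one of them has $h(0)\le L/2$. The corresponding vacant sheet has nonzero intersection number with $D$, and hence with every chain bounded by $\gamma_L$. This excludes $\mathcal W_L$.

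Let $s>s_k$, and take a sheet in $O_{s'}$ for some $s'\in(s_k,s)$. Its part over $D$ is a chain with boundary in
\[ Y=\{u\in\partial D,\ -W\le y\le h(u)+W,\ |v|\le W\}. \]
The set $Y$ deformation retracts to $\gamma_L$. Since the sheet has nonzero degree, this boundary is homologous in $Y$ to a nonzero multiple of $\gamma_L$. With probability at least $1/2$, the set $Y$ meets at most $CL^{k-1}$ unit cubes. The points with marks in $(s',s]$ are independent of $h$, and their balls then cover $Y$ with probability at least $\exp(-CL^{k-1})$. In that case $\mathcal W_L$ holds.
\end{proof}

\section{From one giant cycle to sheets}

In this section we derive Proposition \ref{prop:sheet} from Theorem \ref{thm:resample}. Choose $g$ so that $g_1:=4^dg$ satisfies $(3d+4)g_1\le s'-s$. Choose $\eps$ as in Theorem \ref{thm:resample}, with $\ell\le g$, and set $K=d/\eps$. We let $w\to\infty$ along a sequence on which giant cycles have probability bounded below. Constants do not depend on $w$ until $w$ is fixed.

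\subsection{Transferring a cycle}

A \emph{tile} is a cube of the grid of side $w/4$. Color the tiles with $4^d$ colors according to their position modulo $w$. Suppose that in every box of side $w$, the processes $\Pi$ and $\Pi'$ are independent Poisson processes. They need not be Poisson globally.

Given a set $\mathcal S$ of tiles, let $\Pi_j$ equal $\Pi'$ on the tiles of $\mathcal S$ of color at most $j$, and equal $\Pi$ elsewhere. A tile $Q\in\mathcal S$ of color $j$ is \emph{good} at level $a$ if
\[ Z_{2Q}(X_{a+(j-1)g}(\Pi_{j-1}))\subset Z_{2Q}(X_{a+jg}(\Pi_j)). \]

\begin{lem}\label{lem:transfer}
Each tile is good with probability $1-o(1)$. Let $z$ be a locally finite cycle in $X_a(\Pi)$, and suppose that all tiles of $\mathcal S$ within $\ell^\infty$-distance $4^dw$ of $z$ are good. Then by adding to $z$ a cycle in $2Q$ for each such tile $Q$, we can obtain a cycle in $X_{a+g_1}(\Pi_{4^d})$.
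\end{lem}
\begin{proof}
The first claim is Theorem \ref{thm:resample}. For the second, treat the colors in order. The doubled tiles of one color are disjoint, and we apply Lemma \ref{lem:surgery} in those that meet the current cycle. Each round enlarges the support by at most $w/2$.
\end{proof}

The added cycles lie in contractible boxes, so they do not change degrees.

\subsection{Topological ingredient: confining a cycle}

A giant cycle might fill the whole torus, so we must first make it thin. Put $s_i=s+\ell+3ig_1$. After permuting the coordinates and passing to a subsequence, we may assume that with probability bounded below, some cycle in $O_s$ has nonzero degree over the first $k$ coordinates.

\begin{lem}\label{lem:confine}
Let $0\le i\le d-k$. With probability bounded below, the set $X_{s_i}\subset\T_w^{d-i}\times\R^i$ contains a cycle in $\T_w^{d-i}\times[-Cw,Cw]^i$ with nonzero degree over $\T_w^k$.
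\end{lem}
\begin{proof}
The case $i=0$ follows from Lemma \ref{lem:deform}. Suppose that $z$ is such a cycle, with $i<d-k$. Unroll the last circle to a line. This gives a periodic process $\tilde\Pi$ and a cycle $\tilde z=\sum_{j\in\Z}\tau^jc$, where $\tau$ is the translation by $w$ and $c$ is a finite chain lifting $z$.

Let $\phi$ act on the unrolled coordinate only. It is the identity on $(-\infty,0]$, stretches $[0,Kw]$ linearly onto $[0,(K+1)w]$, and equals $\tau$ on $[Kw,\infty)$. For large $J$,
\[ \tilde z-\phi_*\tilde z=\tau^{J+1}c+\sum_{|j|\le J}(\tau^jc-\phi_*\tau^jc). \]
This is a finite cycle. The projection to $\T_w^k$ is unaffected by $\tau$ and $\phi$, so its degree is that of $z$.

It remains to place the two terms in the same random set. By Lemma \ref{lem:deform}, $\phi_*\tilde z$ lies in $X_{s_i+\ell}(\tilde\Pi^\phi)$. Both $\tilde\Pi$ and $\tilde\Pi^\phi$ are Poisson in every box of side $w$. By periodicity, they agree outside the slab where the unrolled coordinate lies in $[0,(K+1)w]$. Let $\mathcal S$ consist of the tiles in this slab, and let $\Pi'$ be an independent Poisson process. Apply Lemma \ref{lem:transfer} to $\tilde z$ with $(\tilde\Pi,\Pi')$, and to $\phi_*\tilde z$ with $(\tilde\Pi^\phi,\Pi')$. The two final processes coincide, and the difference of the two resulting cycles is finite with nonzero degree. Apply Lemma \ref{lem:transfer} once more, now with all tiles, to transfer this difference to a new independent Poisson process.

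The level has increased by $\ell+2g_1\le3g_1$. A bounded number of tiles was used, so the probability has decreased by $o(1)$.
\end{proof}

\subsection{Geometric ingredient: bending a sheet}

\begin{proof}[Proof of Proposition \ref{prop:sheet}]
Lift the process and the cycle of Lemma \ref{lem:confine}, for $i=d-k$, to $\M\times\R^{d-k}$. We obtain a periodic process $\tilde\Pi$ and, with probability bounded below, a sheet $\tilde z$ within distance $Cw$ of $\M\times\{0\}$. Let $\Pi$ be an independent Poisson process.

Let $\mathbb G$ be the grid of spacing $Kw$ in $\M$. Consider functions $m:\mathbb G\to\Z_{\ge0}$ that change by at most one between neighbors. For each of them let $h$ be the multilinear interpolation of $wm$. Then $\phi_h(u,y,v)=(u,y+h(u),v)$ is a deformation, and $\tilde\Pi^{\phi_h}$ is Poisson in every box of side $w$. By Lemmas \ref{lem:deform} and \ref{lem:transfer}, the sheet $(\phi_h)_*\tilde z$ can be transferred to $O_{s'}(\Pi)$ if every tile within distance $Cw$ of the graph $\{(u,h(u),0)\}$ is good for $(\tilde\Pi^{\phi_h},\Pi)$ at level $s_{d-k}+\ell$.

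Call a tile \emph{safe} if it is good for every $h$ whose graph passes within that distance of it. Goodness depends only on the values of $h$ near the tile. Up to translations by $w\Z^{k+1}$ in $(u,y)$, there is a bounded number of such local situations, and they do not depend on $\M$. Given $\delta>0$, Markov's inequality therefore lets us fix a large $w$, and a realization of $\tilde\Pi$ containing $\tilde z$, such that every tile is safe with probability at least $1-\delta$. From now on only $\Pi$ is random.

Call $(u,j)\in\mathbb G\times\Z_{\ge0}$ \emph{blocked} if an unsafe tile lies within distance $C'w$ of $(u,jw,0)$. If $C'$ is large enough, it suffices to find $m$ whose graph contains no blocked vertex. These events have bounded range of dependence. Hence any $q$ given vertices are all blocked with probability at most $\delta_1^q$, where $\delta_1\to0$ as $\delta\to0$.

Following \cite{DDGHS}, consider paths that start at height $0$ and use two kinds of steps. One goes from a blocked vertex $(u,j)$ to $(u,j+1)$. The other goes from any $(u,j)$ with $j\ge1$ to $(u',j-1)$, where $u'$ is a neighbor of $u$. Let $m(u)$ be the greatest height reachable over $u$. A self-avoiding path to $(u,j)$ with $q$ downward steps contains $j+q$ blocked vertices, and there are at most $(2k+1)^{j+2q}$ such paths. For small $\delta$ this gives $\P(m(u)\ge j)\le e^{-j}$. By maximality, $(u,m(u))$ is not blocked, and $m(u')\ge m(u)-1$ for neighbors. The proposition follows, with $W$ a large multiple of $Kw$.
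\end{proof}

\section{The resampling theorem}

Let $U=2Q$, $V=C_{k-1}(\partial U)$ and $Z(x,s)=Z_U(X(x,s))$. We also need the dual family $Z^*(x,s)=Z(x^c,-s)^\perp\subset V^*$, for which the signs of all marks are reversed. We call either family a \emph{system}, and denote it by $Z$. A \emph{sample} $x$ is a collection of marks $(t_e)$, and $Z_s(x)=Z(x_s,s)$. A site $e$ is \emph{pivotal} at level $s$ if $Z(x_s\cup e,s)\ne Z(x_s\setminus e,s)$.

We use Russo's formula in the following form. The density of $t_e$ is bounded below on the range of levels. So if the events $\mathcal A_e(s)$ do not depend on $t_e$, then for any interval $J$ of levels,
\begin{equation}\label{eq:russo}
\sum_e\int_J\P(\mathcal A_e(s))\,ds\le C\,\E\,\#\{e:t_e\in J,\ \mathcal A_e(t_e)\text{ holds}\}.
\end{equation}

\begin{lem}\label{lem:system}
Every system has the following properties.
\begin{enumerate}
\item[(a)] $Z(x,s)$ increases with $x$ and $s$. Opening a site raises its dimension by at most $C$.
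\item[(b)] Let $B(e,\rho)\subset U$, with $\rho$ large. If $e$ is pivotal at level $s$, then an event determined by $x_s\cap B(e,\rho)$ occurs. Its probability $\delta_\rho(s)$ satisfies $\int\delta_\rho(s)\,ds\le C/\rho$.
\item[(c)] Let $\phi$ be a deformation equal to the identity outside a box $\Gamma\subset\operatorname{int}U$. Let $S,T$ be sets of sites, where $T$ contains all sites within distance $C$ of $\phi(S)$. Given the marks outside $\Gamma$, two samples $x,x'$ can be coupled so that
\[ Z(x_s\cup S,s)\subset Z(x'_{s+\ell}\cup T,s+\ell). \]
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) holds since a site affects a bounded number of cells.

For (b), take the event that $e$ is pivotal for $Z_{B(e,\rho/2)}$. By Lemma \ref{lem:surgery}, a site that is pivotal for a box is pivotal for every smaller box containing it well inside. This gives the implication. It also shows that each $e\in B(0,\rho/8)$ for which the event occurs is pivotal for $Z_{B(0,\rho/4)}$. That space has dimension at most $C\rho^{d-1}$, so \eqref{eq:russo} gives $c\rho^d\int\delta_\rho\le C\rho^{d-1}$.

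For (c), generate $x$ from $\Pi$ and $x'$ from $\Pi^\phi$. Changing the sites of $S$ affects $X$ only in a bounded neighborhood of $S$. The image of this neighborhood under $\phi$ is entirely present when $T$ is open, and entirely absent when $T$ is closed. By Lemma \ref{lem:deform}, $\phi$ therefore maps one cubical set into the other; for the dual family, $\phi^{-1}$ does. Both maps preserve $U$ and fix $\partial U$, so they carry fillings to fillings.
\end{proof}

\subsection{The contraction inequality}

\begin{prop}\label{prop:contract}
Fix a system, $\alpha>0$, and levels with $b-a\ge12\ell$. Let $U''\subset U'\subset U$ be boxes, with $U''$ at distance at least $\alpha N$ from $\partial U'$. Fix the marks outside $U'$, and a subspace $F$. Let $x$ be a sample, and obtain $y$ by resampling it in $U''$. Then for large $N$, uniformly in $F$ and in the fixed marks,
\[ \E[Z_a(x):F+Z_b(y)]\le N^{-\kappa(b-a)}\big(1+\E[Z_{a+6\ell}(x):F]\big), \]
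where $\kappa(t):=c_0t/\log(1/\eps)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:resample}]
Put $g_0=\eps^{1/3}$, $m=\lceil2d/\kappa(g_0)\rceil$ and $m'=\lceil2d/\kappa(g/2)\rceil$. For small $\eps$ we have $12\ell m\le g_0$ and $6g_0m'\le g$. Take evenly spaced boxes
\[ 2Q=U_0\supset U_1\supset\dots\supset U_{m'(m+1)}=Q. \]
Let $\Psi_j(a,b)$ be the maximum over $i\ge j$ of $\E[Z_a(x):Z_b(y)]$, where $x,y$ agree outside $U_i$ and are independent inside. We claim that if $b-a\ge g/2$, then
\begin{equation}\label{eq:iterate}
\Psi_{j+m+1}(a,b)\le o(1)+mN^{-\kappa(g/2)}\,\Psi_j(a+g_0,b-2g_0).
\end{equation}

Fix $i\ge j$ with $i+m+1\le m'(m+1)$. For $1\le l\le m+1$, obtain $y^l$ from $y$ by resampling in $U_{i+l}$, independently for each $l$. For $0\le l\le m$ put
\[ F_l=V\cap\bigcap_{1\le l'\le l}Z_{b-2g_0}(y^{l'}),\qquad b_l=b-6\ell(m-l). \]
The space $F_{l-1}$ is independent of the marks of $y$ in $U_{i+l-1}$. Condition on it and on the marks outside that box. Proposition \ref{prop:contract} for the dual system, with the subspace $F_{l-1}^\perp$, gives
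\[ \E[F_l:Z_{b_l}(y)]\le N^{-\kappa(g_0)}\big(1+\E[F_{l-1}:Z_{b_{l-1}}(y)]\big). \]
Since $\dim V\le N^d$ for large $N$, it follows that $\E[F_m:Z_b(y)]=o(1)$.

Now let $x=y^{m+1}$. We have
\[ [Z_a(x):Z_b(y)]\le[Z_a(x):F_m+Z_b(y)]+[F_m:Z_b(y)]. \]
Apply Proposition \ref{prop:contract} to the first term, with $U'=U_{i+m}$, and use
\[ [Z_{a+6\ell}(x):F_m]\le\sum_{l=1}^m[Z_{a+g_0}(x):Z_{b-2g_0}(y^l)]. \]
The samples $x$ and $y^l$ agree outside $U_{i+l}$ and are independent inside. This proves \eqref{eq:iterate}.

Starting from $(a,b)=(s,s+g)$, we can apply \eqref{eq:iterate} $m'$ times, because $3g_0m'\le g/2$. This yields $\Psi_{m'(m+1)}(s,s+g)\le o(1)+CN^{-2d}N^d$. Markov's inequality finishes the proof.
\end{proof}

\subsection{Cells and screening}

We now prepare the proof of Proposition \ref{prop:contract}. Replace every subspace by its image modulo $F$. Lemma \ref{lem:system} remains valid, and pivotality now refers to these images. Put
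\[ D=1+\E\dim Z_{a+6\ell}(x). \]
For a set $S$ of sites in $U'$, let $\pi_s(S)$ be the expected number of its sites that are pivotal at level $s$. Let $\pi(S)=\int_a^{a+6\ell}\pi_s(S)\,ds$. By \eqref{eq:russo}, $\pi(U')\le CD$. If $x'$ is obtained from $x$ by resampling $S$, then resampling one site at a time shows that
\begin{equation}\label{eq:ES}
\E[Z_s(x):Z_s(x')]\le C\pi_s(S).
\end{equation}

Let $\theta$ be the exponent of Lemma \ref{lem:hyper} for the gap $(b-a)/2$, and set
\[ \rho=N^{1/(2d)},\qquad M=N^{\theta/(8d^2)},\qquad\text{so that}\quad\rho^{-\theta/2}=M^{-2d}. \]
For a cube $\Gamma$ of side $q$, let $\Gamma^\partial$ be the set of its sites within distance $q/M$ of its boundary.

Take a dyadic grid whose largest cubes have side in $[\alpha N/8,\alpha N/4]$, and keep those that meet $U''$. Subdivide a cube $\Gamma$ as long as $\pi(\Gamma)>1$. We call the final cubes \emph{cells}. By Lemma \ref{lem:system}(b), each site in them has $\pi(e)\le C/N$. Hence cells have side at least $cN^{1/d}$, and $B(e,\rho)\subset\Gamma$ for $e\in\Gamma\setminus\Gamma^\partial$. For a suitable position of the grid,
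\begin{equation}\label{eq:cells}
\#\{\text{cells}\}\le CD\log N,\qquad\sum_\Gamma\pi(\Gamma^\partial)\le CM^{-1}D\log N.
\end{equation}
Indeed, at most $CD$ cubes of each size are subdivided. Under a uniform shift of the grid, a given site lies in the boundary layer of its cube of a given size with probability at most $C/M$.

Choose $s_1\in[a+5\ell,a+6\ell]$ with $\pi_{s_1}(U')\le CD$. The next lemma is proved in Section 7. It says that $Z_{a+\ell}(x)$ is nearly contained in a space that ignores the marks of $x$ in a given cell.

\begin{lem}\label{lem:screen}
For every cell $\Gamma$ there is a deterministic set $T$ of at most $M^{2d}N^{o(1)}$ sites with the following property. Let $x^0,\dots,x^\nu$ be independent resamplings of $x$ in $\Gamma$, where $\nu=\lceil\log^2N\rceil$, and put
\[ R_\Gamma=\sum_{i=0}^\nu Z(x^i_{s_1}\cup T,s_1),\qquad\xi_\Gamma=[Z_{a+\ell}(x):R_\Gamma]. \]
Then $\E\xi_\Gamma\le N^{o(1)}\big(M^{1/2}\pi(\Gamma^\partial)+N^{-1}\big)$, uniformly in $\Gamma$, $F$ and the fixed marks.
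\end{lem}

Let $R=\sum_\Gamma R_\Gamma$. From \eqref{eq:ES}, \eqref{eq:cells} and Lemma \ref{lem:system}(a) we obtain
\begin{equation}\label{eq:R}
\sum_\Gamma\E\xi_\Gamma\le M^{-1/2}DN^{o(1)},\qquad\E\dim R\le M^{2d}DN^{o(1)}.
\end{equation}

\subsection{Counting collisions}

\begin{proof}[Proof of Proposition \ref{prop:contract}]
For $\lambda\in[0,1]$, obtain $y$ from $x$ by resampling each mark in $U''$ independently with probability $\lambda$. Let $a'\in[a,a+\ell]$ and $b'\in[b-\ell,b]$. At $\lambda=0$ we have $[Z_{a'}(x):Z_{b'}(y)]=0$. At $\lambda=1$ its mean is at least the quantity we wish to bound.

For a site $e$, let $A^+,A^-$ be the space $Z_{a'}(x)$ with $e$ open and closed, respectively. Define $B^\pm$ from $Z_{b'}(y)$ in the same way. Let $p<p'$ be the probabilities that a site is open at levels $a',b'$. Resampling $e$ moves mass $p(1-p')$ out of each of the states $++$, $--$ and into each of the states $+-$, $-+$. Therefore
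\[ \frac d{d\lambda}\E[Z_{a'}(x):Z_{b'}(y)]=p(1-p')\sum_{e\in U''}\E\dim\frac{A^+\cap B^+}{(A^+\cap B^-)+(A^-\cap B^+)}. \]
Each dimension is at most $C$. It vanishes unless there is a \emph{collision} at $e$, meaning a vector $v\in A^+\cap B^+$ outside $A^-\cup B^-$. It thus suffices to prove, for every $\lambda$, that
\begin{equation}\label{eq:collision}
\iint\sum_{e\in U''}\P(\text{collision at }e)\,da'\,db'\le M^{-1/2}DN^{o(1)}.
\end{equation}

Sites in the layers $\Gamma^\partial$ are covered by \eqref{eq:cells}, since a collision makes $e$ pivotal. For $e\in\Gamma\setminus\Gamma^\partial$, a collision implies one of three events:
\begin{enumerate}
\item[(i)] $A^+\not\subset A^-+R_\Gamma$;
\item[(ii)] $A^+\subset A^-+R_\Gamma$ and $[A^-:R_\Gamma+B^+]<[A^-:R_\Gamma+B^-]$;
\item[(iii)] $A^+\ne A^-$ and $R_\Gamma\cap B^+\ne R_\Gamma\cap B^-$.
\end{enumerate}
To see this, suppose that (i) and (iii) fail. Then $R_\Gamma\cap B^+\subset B^-$, so $v\in B^+\setminus B^-$ does not lie in $R_\Gamma+B^-$. Since $v\in A^-+R_\Gamma$, we get (ii). None of these events depends on the two marks at $e$, so \eqref{eq:russo} applies to them.

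\smallskip\noindent\underline{Bounding (i) and (ii).} If (i) holds when $a'$ equals the $x$-mark of $e$, then $[Z_{a'}(x):R_\Gamma]$ increases at that level. If (ii) holds when $b'$ equals the $y$-mark of $e$, then $[Z_{a'}(x):R_\Gamma+Z_{b'}(y)]$ decreases at that level. Either can happen for at most $\xi_\Gamma$ sites of $\Gamma$. The total contribution is at most $C\sum_\Gamma\E\xi_\Gamma$, which is bounded in \eqref{eq:R}.

\smallskip\noindent\underline{Bounding (iii).} Let $\mathcal A_e$ and $\mathcal B_e$ be the two conditions in (iii). Condition on $R_\Gamma$ and on the marks of $x,y$ outside $B(e,\rho)$. As $B(e,\rho)\subset\Gamma$, the remaining marks keep their joint law. Now $\mathcal A_e$ depends only on $x_{a'}$, and has conditional probability at most $\delta_\rho(a')$. The event $\mathcal B_e$ depends only on $y_{b'}$. Lemma \ref{lem:hyper} and the Cauchy--Schwarz inequality give
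\[ \P(\mathcal A_e\cap\mathcal B_e)\le\delta_\rho(a')^{\theta/2}\,\P(\mathcal A_e)^{1/2}\,\P(\mathcal B_e)^{1/2}. \]
We have $\int\sum_e\P(\mathcal A_e)\,da'\le CD$. If $\mathcal B_e$ holds when $b'$ equals the $y$-mark of $e$, then $R\cap Z_{b'}(y)$ grows at that level. Hence $\int\sum_e\P(\mathcal B_e)\,db'\le C\,\E\dim R$, where the sum runs over all cells. Finally, $\int\delta_\rho^\theta\le C\rho^{-\theta}$ by Jensen's inequality. By Cauchy--Schwarz and \eqref{eq:R}, the contribution of (iii) is at most
\[ C\rho^{-\theta/2}(D\,\E\dim R)^{1/2}\le M^{-d}DN^{o(1)}. \]
This proves \eqref{eq:collision}, and the proposition follows with $\kappa(b-a)=\theta/(20d^2)$.
\end{proof}

\section{Screening rare patterns}

It remains to prove Lemma \ref{lem:screen}. Fix a cell $\Gamma$ of side $q$.

\subsection{Geometric ingredient (revisited): moving finitely many points}

\begin{lem}\label{lem:snap}
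For every fixed $m$ there is a set $T_*$ of at most $CM^d\log^mN$ points with the following property. The centers of any $m$ or fewer sites in $\Gamma\setminus\Gamma^\partial$ are mapped into $T_*$ by some deformation that is the identity outside $\Gamma$.
\end{lem}
\begin{proof}
Put $\sigma_0=q/(2M)$, and let $T_0$ be an $(\eps\sigma_0/m)$-net of $\Gamma$ with $CM^d$ points. For each dyadic $\sigma\in[\eps/2,N]$, take an $(\eps\sigma/m)$-net of the ball of radius $4\sigma$ around $0$. Let $G$ be the union of these nets and $\{0\}$, so that $|G|\le C\log N$. Set $T_*=T_0+G+\dots+G$, with $m$ copies of $G$.

Given the centers $u_1,u_2,\dots$, we build $\phi$ from the identity in at most $m$ steps. At step $i$, let $\sigma_i$ be the minimum of $\sigma_0$ and the distances $|u_i-u_j|$ for $j<i$. Add to $\phi$ the function $v_i\max(0,1-|z-u_i|/\sigma_i)$, where $|v_i|\le\eps\sigma_i/m$. This function is $(\eps/m)$-Lipschitz, and it vanishes at the earlier points and outside $\Gamma$. If $\sigma_i=\sigma_0$, choose $v_i$ so that $\phi(u_i)\in T_0$. Otherwise $\sigma_i=|u_i-u_j|$ for some $j<i$, and the current images of $u_i,u_j$ are at most $2\sigma_i$ apart. Choose $v_i$ so that $\phi(u_i)\in\phi(u_j)+G$.
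\end{proof}

\subsection{Proof of the screening lemma}

\begin{proof}[Proof of Lemma \ref{lem:screen}]
Write $\bar Z$ for the image of $Z$ modulo $Z_{s_1}(x^0)$.

\smallskip\noindent\underline{Part I: the dimension is logarithmic.} We show that for $J=\lceil C\log N\rceil$,
\begin{equation}\label{eq:tail}
\P(\dim\bar Z_{a+2\ell}(x)>J)\le N^{-2d}.
\end{equation}
Since $\pi(\Gamma)\le1$, some $s\in[a+3\ell,a+4\ell]$ has $\pi_s(\Gamma)\le1/\ell$. By \eqref{eq:ES}, the event $[Z_s(x):Z_s(x^0)]\le C$ has probability at least $1/2$.

Write each of the independent marks in $x,x^0$ as an increasing function of a standard Gaussian variable. By Gaussian isoperimetry, except with probability $N^{-2d}$, the Gaussian vector lies within Euclidean distance $C\sqrt{\log N}$ of a point of that event. Denote the samples at this point by $\tilde x,\tilde x^0$. All but $C\log N$ coordinates differ by less than a small constant. Outside these coordinates we have $x_{s-\ell}\subset\tilde x_s$ and $\tilde x^0_s\subset x^0_{s+\ell}$. As $a+2\ell\le s-\ell$ and $s+\ell\le s_1$, Lemma \ref{lem:system}(a) gives \eqref{eq:tail}.

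\smallskip\noindent\underline{Part II: frequent vectors.} Let $m$ and $\tau>0$ be constants chosen below. Let $T$ consist of the sites within distance $CM$ of the set $T_*$ in Lemma \ref{lem:snap}. Let $\mathcal G$ be generated by $x^0$, which includes the marks outside $\Gamma$. Call a vector $v$ \emph{frequent} if
\[ \P\big(v\in\bar Z(x_{s_1}\cup T,s_1)\mid\mathcal G\big)\ge\tau, \]
and let $Y$ be the span of the frequent vectors. Taking a basis of frequent vectors, we see that the image of $R_\Gamma$ contains $Y$ except with probability $N^d(1-\tau)^\nu\le N^{-2d}$. In view of \eqref{eq:tail}, it is enough to prove that, for a large constant $C_1$,
\begin{equation}\label{eq:goal}
\P(\bar Z_{a+\ell}(x)\not\subset Y)\le N^{-1}+C_1M^{1/2}\pi(\Gamma^\partial).
\end{equation}
Suppose that this fails.

\smallskip\noindent\underline{Part III: a stable value of $\bar Z$.} Choose a constant $\beta>0$ with $e^{\beta(J+1)}\le M^{1/2}$. Define the increasing function
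\[ \Phi(x,s)=\mathbf 1\{\bar Z(x,s)\not\subset Y\}\exp\big(\beta\min(\dim\bar Z(x,s),J+1)\big), \]
and put
\[ \varphi(s)=\E\Phi(x_s,s),\qquad\Delta(s)=\sum_{e\in\Gamma}\E\big(\Phi(x_s\cup e,s)-\Phi(x_s\setminus e,s)\big). \]
The marks of $x$ in $\Gamma$ are independent of $\mathcal G$. So, as in \eqref{eq:russo}, $\Delta\le C\varphi'$ almost everywhere. On $[a+\ell,a+2\ell]$ we have $N^{-1}\le\varphi\le M^{1/2}$, and thus $\int\Delta/\varphi\le C\log N$. By Markov's inequality, some level $s$ in this interval satisfies
\[ \Delta(s)\le C\varphi(s)\log N,\qquad\pi_s(\Gamma^\partial)\le C\pi(\Gamma^\partial),\qquad\delta_M(s)\le M^{-1/2}. \]

Given $\mathcal G$, consider the subspaces $H\not\subset Y$ with $\dim H\le J$. View $f_H=\mathbf 1\{\bar Z_s(x)=H\}$ as a function of $x_s\cap\Gamma$. Let $\mu_H$ be its mean, and let $I_H(S)$ be the expected number of sites in $S$ that are pivotal for it. Write $\Sigma(\cdot)=\E\sum_He^{\beta\dim H}(\cdot)$. Then
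\begin{align*}
\Sigma(\mu_H)&\ge\varphi(s)/2,\\
\Sigma(I_H(\Gamma))&\le C\Delta(s)\le C\varphi(s)\log N,\\
\Sigma(I_H(\Gamma^\partial))&\le2M^{1/2}\pi_s(\Gamma^\partial)\le\varphi(s)/32.
\end{align*}
The first line follows from \eqref{eq:tail}. For the second, a flip that takes $\bar Z$ to or from $H$ changes its dimension. It therefore changes $\Phi$ by at least $(1-e^{-\beta})e^{\beta\dim H}$, and each flip involves at most two spaces $H$. The third line uses the failure of \eqref{eq:goal}, with $C_1$ large.

Hence, for a constant $K_0$, we have $\Sigma\big(I_H(\Gamma)/(K_0\log M)+8I_H(\Gamma^\partial)\big)\le\Sigma(\mu_H)$. With positive probability over $\mathcal G$, some $H\not\subset Y$ therefore satisfies
\[ \mu_H>0,\qquad I_H(\Gamma)\le K_0\mu_H\log M,\qquad I_H(\Gamma^\partial)\le\mu_H/8. \]
The constant $K_0$ does not depend on $m$, $\tau$ or $Y$. We may thus take $m,\tau$ to be the constants that Lemma \ref{lem:boost} provides for $K_0$.

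\smallskip\noindent\underline{Part IV: moving the pattern.} Lemma \ref{lem:boost} applies to $f_H$, by Lemma \ref{lem:system}(b) and the bound on $\delta_M(s)$. It gives a union $S\subset\Gamma\setminus\Gamma^\partial$ of at most $m$ blocks of side $M$, and a pattern on $S$, given which $\bar Z_s(x)=H$ with probability at least $\tau$. Fix $v\in H\setminus Y$. By monotonicity,
\[ \P\big(v\in\bar Z(x_s\cup S,s)\mid\mathcal G\big)\ge\tau. \]
Use Lemma \ref{lem:snap} to move one site of each block into $T_*$. Then $S$ and $T$ satisfy the condition of Lemma \ref{lem:system}(c). Since $s+\ell\le s_1$, it follows that $v$ is frequent. This contradicts $v\notin Y$, and proves \eqref{eq:goal}.
\end{proof}

\section{Conclusion}

In each degree $1\le k\le d-1$, one constant governs both the formation of giant cycles and the passage from an area law to a perimeter law. Several questions are not settled here.
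\begin{itemize}
\item We did not treat plaquette percolation on $\Z^d$. Our proof uses that a small deformation is dominated by a small sprinkling, and we know no substitute for this on a fixed lattice.
\item The conjecture in \cite{BS} also asserts that the constants increase strictly with $k$, and that $\Lambda_{d-1}$ is the vacant percolation threshold. We have addressed only the existence of the constants.
\item We expect $\Lambda_k$ to be the threshold on every closed Riemannian $d$-manifold. Proving this would require joining sheets of different directions.
\item Theorem \ref{thm:resample} holds at the critical level as well. A version with $g\to0$ would bound the width of the critical window.
\end{itemize}

\appendix
\section{Hypercontractive estimates}

Give $\{0,1\}^\Gamma$ the product measure with parameter $p$, and let $\hat f(S)$ be the coefficients of $f$ in the orthonormal product basis. We use two known inequalities. The first is the general hypercontractivity theorem \cite[Section 10.3]{OD}, which gives, for $f$ with values in $\{0,\pm1\}$ and $\theta\in(0,1)$,
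\begin{equation}\label{eq:hc}
\sum_S\varrho^{|S|}\hat f(S)^2\le\P(f\ne0)^{1+\theta}\qquad\text{if}\quad0\le\varrho\le\tfrac{1-\theta}{1+\theta}\min(p,1-p)^\theta.
\end{equation}
The second is Bourgain's square function inequality, which follows from the randomization theorem and Bonami's lemma \cite[Section 10.4]{OD}. If $h=\sum_{|A|\le m}h_A$ is the Hoeffding decomposition of a function on any finite product space, then
\begin{equation}\label{eq:square}
\E h^4\le C_m\,\E\Big(\sum_Ah_A^2\Big)^2,
\end{equation}
where $C_m$ depends only on $m$.

\begin{lem}\label{lem:hyper}
Obtain $y$ from $x$ by resampling the marks independently, each with some probability. Let $b'-a'\ge\gamma>0$. If $\mathcal A$ depends only on $x_{a'}$ and $\mathcal B$ only on $y_{b'}$, then
\[ \P(\mathcal A\cap\mathcal B)\le(\P(\mathcal A)\P(\mathcal B))^{(1+\theta)/2},\qquad\theta=c(d,\mathcal I)\,\gamma/\log(1/\eps)<1. \]
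\end{lem}
\begin{proof}
For positive levels, the correlation $\varrho_e\ge0$ between the two states of $e$ satisfies
\[ \varrho_e^2\le\frac{\exp(a'\eps^d)-1}{\exp(b'\eps^d)-1}\le\frac{a'}{b'}. \]
Negative levels are handled by taking complements. In both cases $\varrho_e\le1-c(\mathcal I)\gamma$. Now
\[ \P(\mathcal A\cap\mathcal B)=\sum_S\hat{\mathbf 1}_{\mathcal A}(S)\,\hat{\mathbf 1}_{\mathcal B}(S)\prod_{e\in S}\varrho_e. \]
Apply Cauchy--Schwarz and \eqref{eq:hc}, using $\min(p,1-p)\ge c(\mathcal I)\eps^d$.
\end{proof}

\begin{lem}\label{lem:boost}
Let $p$ range over a compact subset of $(0,1)$, and fix $K_0$. There are $m$ and $\tau>0$ such that the following holds for large $M$. Let $f:\{0,1\}^\Gamma\to\{0,1\}$ have mean $\mu>0$, and let $I(S)$ be the expected number of its pivotal sites in $S$. Suppose that
\[ I(\Gamma)\le K_0\mu\log M,\qquad I(\Gamma^\partial)\le\mu/8. \]
Suppose also that each $e\notin\Gamma^\partial$ is pivotal with probability at most $M^{-1/2}$, given any configuration outside $B(e,M)$. Partition $\Gamma\setminus\Gamma^\partial$ into blocks by a grid of side $M$. Then some pattern on at most $m$ blocks gives $f$ conditional mean at least $\tau$.
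\end{lem}
\begin{proof}
The weights $\hat f(S)^2$ sum to $\mu$, and $\sum_{S\ni e}\hat f(S)^2\le I(e)$. So the sets with $|S|>8K_0\log M$ have weight at most $\mu/8$, as do the sets meeting $\Gamma^\partial$.

For $e\notin\Gamma^\partial$, apply \eqref{eq:hc} with $\varrho=1/2$ to the discrete derivative of $f$ at $e$, conditionally on the sites outside $B(e,M)$. For a constant $\theta'>0$ this gives
\[ \sum_{S\ni e}2^{-|S\cap B(e,M)|}\hat f(S)^2\le M^{-\theta'/2}I(e). \]
Put $J_0=\frac{\theta'}4\log_2M$. The sets containing some $e\notin\Gamma^\partial$ with $|S\cap B(e,M)|\le J_0$ then have weight at most $M^{-\theta'/4}I(\Gamma)\le\mu/8$.

In each remaining set $S$, at most $8K_0\log M/J_0$ sites have pairwise disjoint boxes $B(e,M)$. Hence $S$ meets at most $m$ blocks, for a constant $m$. Let $\bar f$ be the average of $f$ over the sites of $\Gamma^\partial$, and let $\bar f=\sum_Af_A$ be its Hoeffding decomposition over blocks. We have shown that $h=\sum_{|A|\le m}f_A$ satisfies $\E h^2\ge\mu/2$.

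Let $\eta$ be the largest conditional mean of $f$ given a pattern on at most $m$ blocks. For a set $B$ of at most $m$ blocks, the function $\sum_{A\supset B}f_A$ is a signed sum of $2^{|B|}$ partial averages of $\bar f$, each with values in $[0,1]$. Consequently
\[ \sum_{A\supset B}\E(f_A^2\mid x_B)=\E\Big(\big(\textstyle\sum_{A\supset B}f_A\big)^2\,\Big|\,x_B\Big)\le4^m\eta. \]
Group the terms $\E f_A^2f_{A'}^2$ in \eqref{eq:square} according to $B=A\cap A'$. The two factors are independent given $x_B$, so $\E h^4\le C_m8^m\eta\,\E h^2$. By H\"older's inequality,
\[ (\E h^2)^4=(\E\bar fh)^4\le\mu^3\,\E h^4\le C_m8^m\eta\,\mu^3\,\E h^2. \]
Since $\E h^2\ge\mu/2$, we conclude that $\eta\ge(8^{m+1}C_m)^{-1}=:\tau$.
\end{proof}

\end{document}
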